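# Long Range Scattering for Hartree Equations in the Energy Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite energy solutions of the Hartree equation with potential $\kappa|x|^{-\gamma}$ in space dimension $n\ge3$, in the whole long range regime $0<\gamma\le1$, with no weight and no size restriction on the data. To each solution we attach a phase, which solves a Hamilton-Jacobi equation for a truncation of its own potential, and an asymptotic state in $H^1$. For either sign of $\kappa$, we prove that every element of $H^1$ is the asymptotic state of a solution which scatters in the energy norm, and that scattering solutions are stable, uniformly in time, under non localized perturbations. Every radial solution is a modified free wave up to a part with zero asymptotic velocity. For repulsive interactions, asymptotic completeness holds on a dense $G_\delta$ subset of $H^1$ in the Coulomb case, and on a dense $G_\delta$ subset of the radial subspace for every $\gamma$.

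AMS Classification: Primary 35P25. Secondary 35B40, 35Q55.

Key words: Long range scattering, modified wave operators, asymptotic completeness, Hartree equation, energy space.

## 1 Introduction

This paper is concerned with the large time behaviour of the solutions of

$$i\partial_tu+\tfrac12\Delta u=\kappa\,(|x|^{-\gamma}*|u|^2)\,u \tag{1.1}$$

in $\mathbb R^{n+1}$, where $\kappa\in\mathbb R$ and $0<\gamma\le1$. The natural space for (1.1) is $H^1$, where the Cauchy problem is globally well posed and where the $L^2$ norm and the energy

$$E(u)=\tfrac12\|\nabla u\|_2^2+\tfrac\kappa2\iint|x-y|^{-\gamma}|u(x)|^2|u(y)|^2\,dx\,dy$$

are conserved. For $\gamma\le 1$, nonzero solutions are not asymptotically free [13], and the free evolution has to be corrected by a phase.

The existing theory requires decay of the data in space. Modified wave operators were constructed by Ginibre and Ozawa [5] for small asymptotic states $u_+$ and $\gamma=1$. Ginibre and Velo then treated large states and all $0<\gamma\le1$, in Sobolev spaces for $n\geq3$ [7] and in Gevrey spaces for all $n$ [8]. In those works $\widehat u_+$ has many derivatives. The assumption was lowered to $\langle x\rangle^su_+\in L^2$ with $s>1-\gamma/2$ by Nakanishi [18] for $1/2<\gamma\le1$, and a low regularity theory for $\gamma>1/3$ was given in [10]. Recent constructions for power nonlinearities also use weights [20]. In the converse direction, the asymptotic behaviour of solutions is known for small localized data [12, 14, 16, 19].

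Without weights, much more is known in the short range case. Asymptotic completeness in $H^1$ holds for repulsive interactions with $2<\gamma<4\wedge n$ [9], and Nakanishi [17] constructed solutions with arbitrary asymptotic states for short range powers. The long range results known to us concern cubic equations on the line, namely the space-time bounds of [15] and the study of the integrable case in [3]. The latter shows that the usual description by a fixed profile can fail for $L^2$ data.

Here we develop the long range theory for (1.1) in $H^1$, for $n\ge3$ and all $0<\gamma\le1$. We prove the following.

1. Every solution has an asymptotic state $u_+\in H^1$, defined as a weak limit, which depends weakly continuously on the data.
2. Every $u_+\in H^1$ is the asymptotic state of a solution which converges to the modified free wave in the energy norm.
3. Scattering solutions are stable for all large times, up to the phase, under perturbations that are small in $L^2$ and bounded in $H^1$.
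4. Every radial solution converges to its modified free wave in the region $|x|\ge at$, for each $a>0$.
5. If $\kappa>0$, the scattering solutions form a dense $G_\delta$ set in $H^1$ when $\gamma=1$, and in the radial subspace for every $\gamma$. That set contains all the corresponding data of finite variance.

The first four statements hold for both signs of $\kappa$. The phase depends on the solution, as in [12, 16]. For $\gamma>1/2$ it is equivalent to the Dollard phase.

The theory is not complete. We do not know whether the solution in 2 is unique, whether the exceptional set in 5 is empty, or whether 5 holds without symmetry for $\gamma<1$. The method does not cover $n\le2$.

We use the representation of $u$ by an amplitude and a phase from [7, 8]. The treatment of the Hamilton-Jacobi equation follows the linear theory [4], and the truncation of the potential is in the spirit of Lipschitz truncation [1]. Weak compactness was used to construct wave operators in [17]. Section 6 uses a propagation estimate of the type introduced by Graf [11], and the device of Tsutsumi and Yajima [22] of testing the equation against the solution itself. Statement 4 is a long range analogue of decompositions such as that of [21]. The main new ingredient is the estimate (4.1), which is uniform on bounded sets of $H^1$ and assumes no decay of the solution.

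Section 2 explains the construction. Section 3 defines and estimates the phase. Section 4 obtains the asymptotic states, and Section 5 solves the Cauchy problem at infinity. Section 6 deals with completeness. The main result is stated in Section 7 as Proposition 7.1.

We denote by $F$ the unitary Fourier transform, by $\|\cdot\|_r$ the norm in $L^r$ and by $\langle\cdot,\cdot\rangle$ the scalar product in $L^2$. We write $B(x,r)$ for balls, $B_r=B(0,r)$, and $\Sigma=\{u\in H^1:xu\in L^2\}$. We fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We also fix an arbitrarily large $m$ and consider solutions with $\|u\|_2\le m$. Constants $C$ may always depend on $n,\gamma,\kappa,m$.

Throughout the paper, $n\ge3$ and $0<\gamma\le1$.

## 2 Heuristics

Let $M(t)$ be the multiplication by $\exp(ix^2/2t)$ and let $(D(t)f)(x)=(it)^{-n/2}f(x/t)$. For $t\ge1$ we write $u=MDv$. Then (1.1) becomes

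$$i\partial_tv+(2t^2)^{-1}\Delta v=\kappa t^{-\gamma}Vv,\qquad V=|x|^{-\gamma}*\rho,\qquad\rho=|v|^2. \tag{2.1}$$

For a real function $\varphi$, let $D_t=\partial_t-t^{-2}\nabla\varphi\cdot\nabla$. For any amplitude $a$,

$$\begin{aligned}&e^{i\varphi}\big(i\partial_t+(2t^2)^{-1}\Delta-\kappa t^{-\gamma}V\big)e^{-i\varphi}a\\&\quad=iD_ta+(2t^2)^{-1}(\Delta a-ia\Delta\varphi)+\big(\partial_t\varphi-(2t^2)^{-1}|\nabla\varphi|^2-\kappa t^{-\gamma}V\big)a .\end{aligned} \tag{2.2}$$

In [7, 8] the last bracket is set equal to zero. The resulting Hamilton-Jacobi equation has smooth solutions if $t^{-\gamma}\nabla^2V$ decays uniformly like a power of $t$. For a general finite energy solution, however, $\rho$ is only known to be bounded in $L^1$.

We therefore decompose $V$ according to scales. For $s>0$ let

$$k_s(x)=(|x|^2+s^2)^{-1-\gamma/2},\qquad Q_s=k_s*\rho,\qquad\text{so that}\qquad V=\gamma\int_0^\infty Q_s\,s\,ds. \tag{2.3}$$

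The function $Q_s$ decreases with $s$ and measures the second derivatives of $V$ at scale $s$. We discard the scales below a length $\ell$ slightly larger than $t^{-1/2}$, and we cap $Q_s$ at a height $\lambda\ll t^\gamma$. The truncated potential then has the required bounds.

For this to be useful, the cap must be inactive along most characteristics during a whole dyadic interval of time. A lump of radius $\ell$ which makes $Q_\ell\geq\lambda$ has mass at least of order $\lambda\ell^{2+\gamma}$. Since the energy is finite, it moves at bounded speed in the variable $\log t$, and it sweeps a tube of volume $\ell^{n-1}$. All such lumps together sweep a volume $\lambda^{-1}\ell^{n-3-\gamma}$, which is at most $\lambda^{-1}t^{\gamma/2}$ for $n\ge3$. Any power $\lambda$ strictly between $t^{\gamma/2}$ and $t^\gamma$ should therefore work.

Accordingly we set

$$\varepsilon=\gamma/16,\qquad\ell(t)=t^{-1/2+\varepsilon},\qquad\lambda(t)=t^{12\varepsilon}. \tag{2.4}$$

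We fix a smooth function $h$ with $0\le h'\le1$, equal to the identity on $[0,1]$ and constant on $[2,\infty)$, and we define

$$\widetilde V(t)=\gamma\int_{\ell(t)}^\infty\lambda(t)\,h\big(Q_s(t)/\lambda(t)\big)\,s\,ds. \tag{2.5}$$

The phase of $u$ will be the solution of

$$\partial_t\varphi=(2t^2)^{-1}|\nabla\varphi|^2+\kappa t^{-\gamma}\widetilde V,\qquad\varphi(t_0)=0, \tag{2.6}$$

where $t_0$ does not depend on $u$. The amplitude of $u$ is $w=e^{i\varphi}v$.

We shall not estimate $w$ directly. Instead we use (2.2) to build approximate solutions of (2.1), regarded as a linear equation, and we test $v$ against them. This gives weak convergence of $w$, uniformly on bounded sets of $H^1$. The existence of the wave operators, the stability and the $G_\delta$ property all follow from that uniformity.

## 3 The phase and preliminary estimates

We begin with the Cauchy problem at finite times.

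**Lemma 3.1.** *For $u_0\in H^1$, the equation (1.1) has a unique solution $u\in\mathcal C(\mathbb R,H^1)$ with $u(0)=u_0$. It depends continuously on $u_0$, conserves $\|u\|_2$ and $E(u)$, and belongs to $\mathcal C(\mathbb R,\Sigma)$ if $u_0\in\Sigma$. Furthermore:*

*(1) $\sup_t\|u(t)\|_{H^1}$ is bounded in terms of $\|u_0\|_{H^1}$.*

*(2) If $u_k(0)\to u(0)$ weakly in $H^1$, then $u_k\to u$ in $\mathcal C(I,L^2_{loc})$ for every compact interval $I$.*

**Proof.** The first statements are standard [2, 6]. The Hardy inequality gives

$$\||x|^{-\gamma}*(f\bar g)\|_\infty\le C\|f\|_2\|g\|_{H^1}. \tag{3.1}$$

Hence the potential energy is $O(\|u\|_2^3\|u\|_{H^1})$, which proves (1). By (3.1) again, the nonlinearity is Lipschitz for the $L^2$ norm on bounded sets of $H^1$, so that uniqueness holds in $L^\infty(I,H^1)$.

In (2), the sequence is bounded in $L^\infty(I,H^1)\cap W^{1,\infty}(I,H^{-1})$, and is therefore precompact in $\mathcal C(I,L^2_{loc})$. Along a convergent subsequence the potentials converge locally uniformly, by (3.1) and the decay of the kernel. Every limit thus solves (1.1) with initial value $u(0)$, and equals $u$. ∎

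The density $\rho$ satisfies $\partial_t\rho+\nabla\cdot j=0$, with $j=t^{n-1}\operatorname{Im}(\bar u\nabla u)(t,tx)-t^{-1}x\rho$. If $\sup_t\|u(t)\|_{H^1}\le A$, then

$$\int\langle x\rangle^{-1}|j(t,x)|\,dx\le C(A)\,t^{-1}. \tag{3.2}$$

**Lemma 3.2.** *For $0\le i\le4$ and $t\geq1$,*

$$t^{-\gamma}\|\nabla^i\widetilde V(t)\|_\infty\le Ct^{-3\varepsilon}\ell(t)^{-(i-2)_+}. \tag{3.3}$$

**Proof.** We have $|\nabla^ik_s|\le Cs^{-i}k_s$ and $Q_s\le m^2s^{-2-\gamma}$. Since $h$ is constant on $[2,\infty)$, the chain rule gives

$$|\nabla^i(\lambda h(Q_s/\lambda))|\le Cs^{-i}\,(\lambda\wedge s^{-2-\gamma}).$$

Integration against $s\,ds$ over $[\ell,\infty)$ yields $C\lambda$ for $i\le1$, $C\lambda\log(2/\ell)$ for $i=2$, and $C\lambda\ell^{2-i}$ for $i\ge3$. Finally $t^{-\gamma}\lambda=t^{-4\varepsilon}$. ∎

The same proof shows that all space derivatives of $\widetilde V$ are bounded on bounded time intervals.

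**Lemma 3.3.** *There exists $t_0\ge1$, depending only on $n,\gamma,\kappa,m$, with the following properties.*

*(1) The problem (2.6) has a unique solution on $[t_0,\infty)\times\mathbb R^n$ such that*

$$\|\nabla^i\varphi(t)\|_\infty\le Ct^{1-3\varepsilon}\ell(t)^{-(i-2)_+},\qquad0\le i\le4. \tag{3.4}$$

*(2) Let $X(t,t')$ be the flow of the vector field $-t^{-2}\nabla\varphi$ from time $t'$ to time $t$. The maps $X(t,t')$ are uniformly bi-Lipschitz, and*

$$|X(t,t')y-y|\le C(t\wedge t')^{-3\varepsilon},\qquad|\nabla^2X(t,t')|\le C\ell(T)^{-1}, \tag{3.5}$$

*the second bound holding for $t,t'\in[T,2T]$. As $t\to\infty$, $X(t,t')$ converges uniformly to a bi-Lipschitz homeomorphism $X(\infty,t')$.*

*(3) If $u_k(0)\to u(0)$ weakly in $H^1$, then the phases converge locally uniformly in $(t,x)$.*

**Proof.** The method of characteristics gives a unique solution, smooth in $x$, for as long as $\nabla^2\varphi$ is bounded. It satisfies

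$$D_t\nabla\varphi=\kappa t^{-\gamma}\nabla\widetilde V,\qquad D_t\nabla^2\varphi=t^{-2}(\nabla^2\varphi)^2+\kappa t^{-\gamma}\nabla^2\widetilde V. \tag{3.6}$$

Let $C_0t^{-3\varepsilon}$ be the bound given by (3.3) for the last term, and choose $t_0$ such that $16C_0t_0^{-3\varepsilon}\le1$. As long as $\|\nabla^2\varphi\|_\infty\le4C_0t^{1-3\varepsilon}$, the right-hand side of the second equation is at most $2C_0t^{-3\varepsilon}$. Integration then gives $\|\nabla^2\varphi\|_\infty\le3C_0t^{1-3\varepsilon}$. The solution is therefore global, and (3.4) holds for $i=2$.

The cases $i=1$ and $i=0$ follow from (3.6) and (2.6). Differentiating (3.6) gives linear equations for $\nabla^3\varphi$ and $\nabla^4\varphi$, with coefficients $O(t^{-1-3\varepsilon})$. Their sources are $O(t^{-3\varepsilon}\ell^{-1})$ and $O(t^{-3\varepsilon}\ell^{-2})$ respectively. The Gronwall inequality completes the proof of (1), and (2) follows from (3.4) in the same way.

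In (3), Lemma 3.1 implies pointwise convergence of $Q_s$, hence of $\widetilde V$ by dominated convergence. The phases and their gradients are locally equicontinuous. Every limit solves (2.6) and has bounded second derivatives, so that it equals $\varphi$. ∎

**Remark 3.1.** Suppose that $\varphi'$ satisfies (3.4) for $i=1,2$ and solves the equation in (2.6) for large $t$, up to an error in $L^1(dt,L^\infty)$. Then $\varphi-\varphi'$ solves a transport equation with field $-(2t^2)^{-1}\nabla(\varphi+\varphi')$ and integrable source, and therefore converges pointwise as $t\to\infty$. In particular a change of $t_0$ or of $m$ affects the limit of $w$ only by a unimodular factor. If $\rho(t)$ is uniformly bounded, as for the solutions of [7], then $\|V-\widetilde V\|_\infty=O(\ell^2\log t)$, and the same argument applies to the phase used there.

The next lemma makes the counting argument of Section 2 precise.

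**Lemma 3.4.** *Let $\sup_t\|u(t)\|_{H^1}\le A$, $R>0$ and $T\ge t_0$. For $t\in[T,2T]$, let $X_t$ be either $X(t,T)$ or the identity. There exists a $\mathcal C^2$ function $\theta:\mathbb R^n\to[0,1]$ such that*

$$|\nabla^i\theta|\le C\ell(T)^{-i}\quad(i\le2),\qquad|\{y\in B_R:\theta(y)\ne1\}|\le CT^{-4\varepsilon}, \tag{3.7}$$

*and such that, for all $t\in[T,2T]$ and with $S_t=X_t(B_R\cap\operatorname{supp}\theta)$,*

$$t^{-\gamma}\|V(t)-\widetilde V(t)\|_{L^2(S_t)}\le CT^{-1-2\varepsilon}. \tag{3.8}$$

*The constants depend on $A$ and $R$, but not otherwise on $u$, nor on $T$.*

**Proof.** Write $\ell=\ell(T)$, $\lambda=\lambda(T)$ and $K(x)=(|x|^2+\ell^2)^{-(3+\gamma)/2}$. Define

$$q(y)=Q_\ell(T,y)+\int_T^{2T}dt\int dz\,K(X_ty-z)\,\big(|j|+t^{-1}\rho\big)(t,z).$$

By the continuity equation,

$$\frac d{dt}Q_\ell(t,X_ty)=\int\nabla k_\ell(X_ty-z)\cdot\big(\rho\,\partial_tX_ty-j\big)(t,z)\,dz.$$

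We have $|\nabla k_\ell|\le3K$, $|\partial_tX_t|\le C/t$ and $\ell/2\le\ell(t)\le\ell$. Consequently there is a constant $C_1$ such that

$$Q_{\ell(t)}(t,X_ty)\le C_1q(y)\qquad\text{for all }t\in[T,2T].$$

Differentiating the kernels and using (3.5), we obtain $|\nabla^iq|\le C\ell^{-i}q$ for $i\le2$.

Since $n\ge3$, for each fixed $R'$,

$$\int_{B_{R'}}(K+k_\ell)(x-z)\,dx\le C\ell^{-\gamma}\langle z\rangle^{-1}.$$

Together with (3.2) and Lemma 3.3, part (2), this gives $\int_{B_R}q\le C\ell^{-\gamma}\le CT^{8\varepsilon}$. The function $\theta=\chi(C_1q/\lambda)$ then satisfies (3.7), by the Chebyshev inequality.

On $S_t$ we have $Q_s\le\lambda\le\lambda(t)$ for all $s\ge\ell(t)$, so that the cap is inactive. Hence on $S_t$

$$0\le V-\widetilde V\le\big(|x|^{-\gamma}-(|x|^2+\ell^2)^{-\gamma/2}\big)*\rho\le C\ell^2Q_\ell+Z,\qquad Z=(|x|^{-\gamma}1_{B_\ell})*\rho.$$

The first term is at most $C\lambda\ell^2$. For $x\in S_t$ we have $\int_{B(x,\ell)}\rho\le C\lambda\ell^{2+\gamma}$. The Schwarz inequality therefore gives

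$$\int_{S_t}Z^2\le C\lambda\ell^{2+\gamma}\int(|x|^{-2\gamma}1_{B_\ell})*\rho\le C\lambda\ell^{n+2-\gamma}\le C\lambda^2\ell^4.$$

Since $T^{-\gamma}\lambda\ell^2=T^{-1-2\varepsilon}$, this proves (3.8). ∎

## 4 Asymptotic states

We now derive the basic estimate on the amplitude $w=e^{i\varphi}v$.

**Proposition 4.1.** *Let $\sup_t\|u(t)\|_{H^1}\le A$ and $g\in\mathcal C_0^\infty$. Then*

$$|\langle w(t')-w(t),g\rangle|\le C(A,g)\,t^{-2\varepsilon},\qquad t_0\le t\le t'. \tag{4.1}$$

*In particular $w(t)$ has a weak limit $w_+$ in $L^2$ as $t\to\infty$.*

**Proof.** By dyadic summation it suffices to compare the times $T$ and $t\in[T,2T]$. Take $R$ with $\operatorname{supp}g\subset B_R$, and apply Lemma 3.4 with $X_t=X(t,T)$. Put

$$a(t)=(g\theta)\circ X_t^{-1}.$$

Then $D_ta=0$ and $a(t)$ is supported in $S_t$. By (3.5) and (3.7),

$$\|a(t)-g\|_2\le CT^{-2\varepsilon},\qquad\|\Delta a(t)\|_2\le C\ell(T)^{-2}=CT^{1-2\varepsilon}.$$

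By (2.6), the right-hand side of (2.2) reduces to

$$(2t^2)^{-1}(\Delta a-ia\Delta\varphi)+\kappa t^{-\gamma}(\widetilde V-V)a.$$

Its $L^2$ norm is $O(T^{-1-2\varepsilon})$ by (3.4) and (3.8). Testing (2.1) against $e^{-i\varphi}a$, we obtain

$$|\partial_t\langle w,a\rangle|\le CT^{-1-2\varepsilon}.$$

We integrate from $T$ to $t$ and replace $a$ by $g$ at both ends. ∎

To describe the gradient of $u$, we introduce

$$w_1=e^{i\varphi}D^*M^*\nabla u=ixw+t^{-1}e^{i\varphi}\nabla v=ixw+t^{-1}(\nabla w-iw\nabla\varphi). \tag{4.2}$$

This function is bounded in $L^2$. By (3.4), it converges to $ixw_+$ in the sense of distributions. Hence $xw_+\in L^2$, and $w_1$ converges weakly in $L^2$.

**Definition 4.1.** The *asymptotic state* of $u$ is $u_+=F^{-1}w_+\in H^1$. We say that $u$ *scatters* if $w(t)\to w_+$ and $w_1(t)\to ixw_+$ in the norm of $L^2$.

**Lemma 4.1.** *One has $\|w_+\|_2\le\|u\|_2$, with equality if and only if $w(t)$ converges in norm. In that case $\|xw_+\|_2^2\le2E(u)$, with equality if and only if $u$ scatters.*

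**Proof.** The first statement follows from $\|w(t)\|_2=\|u\|_2$. If $w(t)$ converges in norm, then $\rho(t)$ is uniformly integrable. For each fixed $R$, it follows that $\sup_y\int_{B(y,R)}|u(t)|^2\to0$. We split the kernel at $|x|=R$ and use the Hardy inequality for the inner part. This shows that $|x|^{-\gamma}*|u|^2$ tends to zero uniformly. Thus $\|w_1(t)\|_2^2=\|\nabla u(t)\|_2^2\to2E(u)$, and the second statement follows from the weak convergence of $w_1$. ∎

**Proposition 4.2.** *Let $u_k(0)\to u(0)$ weakly in $H^1$, and let $w^{(k)}$ be the amplitude of $u_k$.*

*(1) For each $g\in L^2$, $\sup_{t\ge t_0}|\langle w^{(k)}(t)-w(t),g\rangle|\to0$. In particular $w_+^{(k)}\to w_+$ weakly.*

*(2) If in addition $u$ scatters and $u_k(0)\to u(0)$ in $L^2$, then*

$$\sup_{t\ge t_0}\|w^{(k)}(t)-w(t)\|_2\to0.$$

**Proof.** In (1) we may take $g\in\mathcal C_0^\infty$. On bounded time intervals the result follows from Lemma 3.1 and Lemma 3.3, part (3). Large times are controlled by (4.1), uniformly in $k$.

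In (2), the orbit $\{w(t):t\ge t_0\}$ is precompact in $L^2$. By (1), $\langle w^{(k)}(t)-w(t),w(t)\rangle\to0$ uniformly in $t$. The result follows since $\|w^{(k)}(t)\|_2=\|u_k(0)\|_2\to\|u(0)\|_2$. ∎

For $\gamma>1/2$ the phase can be simplified.

**Proposition 4.3.** *Let $\gamma>1/2$ and $\varphi_D(t)=\kappa\int_{t_0}^tt'^{-\gamma}V(t')\,dt'$. Then $\varphi(t)-\varphi_D(t)$ converges almost everywhere as $t\to\infty$.*

**Proof.** By (2.6), it suffices to show that $t^{-\gamma}|V-\widetilde V|$ and $t^{-2}|\nabla\varphi|^2$ are integrable in time for almost every $x$.

For the first function, we apply Lemma 3.4 with $X_t$ equal to the identity and $T=2^kt_0$. By (3.7) and the Borel-Cantelli lemma, almost every point of $B_R$ lies in only finitely many of the exceptional sets. Outside those sets, (3.8) is summable over $k$ after integration in time.

For the second function, (2.5) gives $|\nabla\widetilde V|\le C|x|^{-1-\gamma}*\rho$, which is bounded in $L^1_{loc}$ uniformly in $t$. Fix $0<\delta<\gamma-1/2$. Then

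$$N(y)=\int_{t_0}^\infty t^{-1-\delta}\,|\nabla\widetilde V(t,X(t,t_0)y)|\,dt$$

is finite almost everywhere. By (3.6), $|\nabla\varphi(t,X(t,t_0)y)|\le CN(y)t^{1-\gamma+\delta}$. Hence $x=X(\infty,t_0)y$ lies within a distance $CN(y)t^{-\gamma+\delta}$ of $X(t,t_0)y$. Since $|\nabla^2\varphi|\le Ct$, we obtain

$$|\nabla\varphi(t,x)|\le CN(y)\,t^{1-\gamma+\delta}.$$

This holds for almost every $x$, and gives the required integrability. ∎

## 5 The Cauchy problem at infinity

We now prescribe the asymptotic state. Since the phase depends on the solution, a fixed point argument is needed already at finite times.

**Proposition 5.1.** *Let $u_+\in H^1$ with $\|u_+\|_2\le m$. There exists a solution $u\in\mathcal C(\mathbb R,H^1)$ of (1.1) which scatters and has $u_+$ as its asymptotic state.*

**Proof.** Let $w_+=Fu_+$. Choose $g_k\in\mathcal C_0^\infty$ with $\|g_k\|_2\le m$ and $\langle x\rangle(g_k-w_+)\to0$ in $L^2$. Then choose $T_k\to\infty$ so fast that

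$$T_k^{-1}\|\nabla g_k\|_2+T_k^{-\gamma}\iint|x-y|^{-\gamma}|g_k(x)|^2|g_k(y)|^2\,dx\,dy\to0. \tag{5.1}$$

*Step 1. Finite final time.* Fix $k$ and a closed ball $B$ containing $\operatorname{supp}g_k$ in its interior. Let $\mathcal K$ be the set of real $\phi\in\mathcal C^1(B)$ such that $|\phi|$, $|\nabla\phi|$ and the Lipschitz constant of $\nabla\phi$ are at most $CT_k^{1-3\varepsilon}$, with $C$ the constant in (3.4). This set is convex and compact in $\mathcal C^1(B)$.

For $\phi\in\mathcal K$, solve (1.1) with $v(T_k)=e^{-i\phi}g_k$, and let $\Gamma(\phi)$ be the restriction to $B$ of the phase of that solution at time $T_k$. By (3.4), $\Gamma$ maps $\mathcal K$ into itself. It is continuous by Lemmas 3.1 and 3.3, since uniform convergence and $\mathcal C^1$ convergence coincide on $\mathcal K$. The Schauder theorem provides a fixed point, that is, a solution $u_k$ whose amplitude satisfies

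$$w^{(k)}(T_k)=g_k.$$

*Step 2. Passage to the limit.* By (4.2), (3.4) and (5.1),

$$\|u_k\|_2\to\|w_+\|_2,\qquad\|\nabla u_k(T_k)\|_2\to\|xw_+\|_2,\qquad2E(u_k)\to\|xw_+\|_2^2.$$

The $u_k$ are therefore bounded in $L^\infty(\mathbb R,H^1)$. By (4.1), for $g\in\mathcal C_0^\infty$,

$$|\langle w_+^{(k)}-g_k,g\rangle|\le CT_k^{-2\varepsilon}$$

with $C$ independent of $k$. Thus $w_+^{(k)}\to w_+$ weakly.

Along a subsequence, $u_k(0)$ converges weakly in $H^1$. Let $u$ be the solution having the limit as initial value. By Proposition 4.2, part (1), its asymptotic state is $u_+$. By Lemma 4.1,

$$\|w_+\|_2\le\|u(0)\|_2\le\lim\|u_k(0)\|_2=\|w_+\|_2.$$

Hence $u_k(0)\to u(0)$ in $L^2$, and the potential energies converge by (3.1). Using Lemma 4.1 once more,

$$\|xw_+\|_2^2\le2E(u)\le\lim2E(u_k)=\|xw_+\|_2^2.$$

Both equalities of Lemma 4.1 hold, so that $u$ scatters. ∎

## 6 Asymptotic completeness

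We first consider the linear equation with the truncated potential,

$$i\partial_t\psi+(2t^2)^{-1}\Delta\psi=\kappa t^{-\gamma}\widetilde V\psi. \tag{6.1}$$

Its propagator is unitary in $L^2$ and preserves the Sobolev spaces. By (3.3), for $t\ge T\geq t_0$,

$$\|\nabla\psi(t)\|_2\le\|\nabla\psi(T)\|_2+Ct^{1-3\varepsilon}\|\psi\|_2. \tag{6.2}$$

**Lemma 6.1.** *For every $L^2$ solution $\psi$ of (6.1), $e^{i\varphi}\psi$ converges in $L^2$ as $t\to\infty$.*

**Proof.** By density we may assume that $\psi(t_0)$ is a Schwartz function. The function $a=e^{i\varphi}\psi$ satisfies

$$\partial_ta=i(2t^2)^{-1}\Delta a+t^{-2}\big(\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi\big)a.$$

The operator on the right is skew-symmetric. Commuting it with derivatives and using (3.4), we obtain for $k=1,2$

$$\partial_t\|\nabla^ka\|_2\le Ct^{-1-3\varepsilon}\sum_{i\le k}\ell^{\,i-k}\|\nabla^ia\|_2.$$

Hence $\|\nabla^ka\|_2\le C\ell^{-k}$, and therefore $\|D_ta\|_2\le Ct^{-1-2\varepsilon}$. It follows that $a(t)\circ X(t,t_0)$ converges in $L^2$. By Lemma 3.3, part (2), so does $a(t)$. ∎

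We say that a closed subgroup $G$ of $O(n)$ is *admissible* if all its orbits on the unit sphere have dimension at least $2$. The full group $O(n)$ is admissible since $n\ge3$. We denote by $H^1_G$ the space of $G$-invariant elements of $H^1$, which is preserved by (1.1).

**Proposition 6.1.** *Let $G$ be admissible and $u(0)\in H^1_G$. Then for each $a>0$,*

$$\|w(t)-w_+\|_{L^2(|x|\ge a)}\to0\qquad\text{as }t\to\infty.$$

**Proof.** Constants may depend on $u$ and on the cutoff functions.

*Step 1. The potential away from the origin.* For $|x|=1$, the map $g\mapsto gx$ has rank at least $2$ everywhere on $G$. By compactness, the Haar measure of $\{g:|gx-y|\le r\}$ is $O(r^2)$, uniformly in $x$ and $y$. Averaging over $G$ and rescaling, we obtain $\int_{B(x,r)}\rho\le Cr^2|x|^{-2}$ for all $x\neq0$. Therefore

$$Q_s(x)\le C|x|^{-2}s^{-\gamma},\qquad V(x)\le C|x|^{-\gamma}.$$

In the region $|x|\ge a$, the cap is inactive for large $t$, since $\ell^{-\gamma}\le t^{8\varepsilon}$. In that region and for large $t$,

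$$t^{-\gamma}|V-\widetilde V|\le Ct^{-\gamma}\ell^{2-\gamma}\le Ct^{-1-6\varepsilon}. \tag{6.3}$$

*Step 2. A propagation estimate.* Let $0<a<b$. Let $f=f(|x|)$ be smooth and constant for $|x|\le a$, with $f''>0$ on $(a,b)$ and $f''=0$ on $[b,\infty)$. Then $f$ is convex, and its Hessian is positive definite in $a<|x|<b$. The quantity

$$\mathcal G(t)=\int\big\{(f-x\cdot\nabla f)(x/t)\,|u|^2+(\nabla f)(x/t)\cdot\operatorname{Im}\bar u\nabla u\big\}dx$$

is bounded. The local conservation laws of mass and momentum give

$$\begin{aligned}\mathcal G'={}&t^{-3}\int\big\{\nabla\bar v\cdot(\nabla^2f)\nabla v-\tfrac14\rho\,\Delta^2f\big\}\,dx\\&+\frac{\kappa\gamma}{2t^{1+\gamma}}\iint\frac{(\nabla f(x)-\nabla f(y))\cdot(x-y)}{|x-y|^{2+\gamma}}\rho(x)\rho(y)\,dx\,dy.\end{aligned}$$

This identity extends from smooth data to $H^1$ by continuity, because $(\nabla^2f)x=0$ for $|x|\ge b$. The double integral is at most $C\int_{|x|\ge a}V\rho$, which is bounded by Step 1. Since $a$ and $b$ are arbitrary,

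$$\int_1^\infty t^{-3}\|\nabla v(t)\|^2_{L^2(K)}\,dt<\infty\qquad\text{for every compact }K\not\ni0. \tag{6.4}$$

*Step 3. Comparison with (6.1).* Take $\chi_1,\chi_2\in\mathcal C_0^\infty(\mathbb R^n\setminus\{0\})$ with values in $[0,1]$ and with $\chi_2=1$ on $\operatorname{supp}\chi_1$. For large $T$, let $\psi$ solve (6.1) with $\psi(T)=\chi_1v(T)$, and put

$$\delta(T)=T^{-1}\|\nabla\psi(T)\|_2+T^{-3\varepsilon},\qquad N(T)=\int\chi_1\rho(T).$$

By (6.2) and (6.3), $\chi_2\psi$ solves the linear equation (2.1) up to an error whose norm in $L^1([T,\infty),L^2)$ is $O(\delta(T))$. Therefore

$$|\langle v(t),\chi_2\psi(t)\rangle-N(T)|\le C\delta(T)\qquad\text{for }t\ge T.$$

We let $t\to\infty$, using Proposition 4.1, Lemma 6.1 and $\|\psi\|_2^2\le N(T)$. This gives $N(T)\le\|\chi_2w_+\|_2N(T)^{1/2}+C\delta(T)$, and hence

$$N(T)\le\|\chi_2w_+\|_2^2+C\delta(T).$$

Fix $\eta>0$. By (6.4), we can choose $T\in[t,(1+\eta)t]$ in such a way that $\delta(T)\to0$ as $t\to\inf ty$. By (3.2), $|N(T)-N(t)|\le C\eta$. Consequently $\limsup N(t)\le\|\chi_2w_+\|_2^2$. Shrinking the cutoffs to a compact set $K\not\ni0$, we obtain

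$$\limsup_{t\to\infty}\int_K|w(t)|^2\le\int_K|w_+|^2.$$

Together with weak convergence, this proves convergence in $L^2(K)$.

It remains to exclude a loss of mass at large $|x|$. For fixed $t$ and $b$, the derivative with respect to $t'$ of $\int(1-\chi(|x|/bt))|u(t')|^2dx$ is $O(1/bt)$. Integration over $[0,t]$ gives $\limsup\int_{|x|\ge b}\rho(t)\le C/b$, which completes the proof. ∎

For $\kappa<0$ one cannot take $a=0$, because of the existence of standing waves.

We now assume $\kappa>0$ and $u(0)\in\Sigma$. The pseudoconformal identity [6, 13] then reads

$$\frac d{dt}\Big(t^{\gamma-2}\|\nabla v\|_2^2+\kappa\int V\rho\Big)=-(2-\gamma)\,t^{\gamma-3}\|\nabla v\|_2^2,$$

and implies for $t\geq 1$

$$\|\nabla v\|_2\le Ct^{1-\gamma/2},\qquad\int V\rho\le C,\qquad\int_1^\infty t^{\gamma-3}\|\nabla v\|_2^2\,dt<\infty. \tag{6.5}$$

These bounds provide the dense set of scattering data that we need.

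**Proposition 6.2.** *Let $\kappa>0$ and $u(0)\in\Sigma$. Assume either that $u(0)\in H^1_G$ with $G$ admissible, or that $\gamma=1$. Then $u$ scatters.*

**Proof.** We first show that it suffices to prove norm convergence of $w$. By (6.5),

$$\partial_t\|(|x|-R)_+v\|_2\le t^{-2}\|\nabla v\|_2\le Ct^{-1-\gamma/2}.$$

Integrating from a large time $T$, and letting first $R$ and then $T$ tend to infinity, we see that $|x|^2\rho(t)$ is tight. If $w$ converges in norm, then so does $xw$, and so does $w_1$ by (4.2) and (6.5).

*The symmetric case.* By (6.5),

$$\Big(\int_{B_a}\rho\Big)^2\le(2a)^\gamma\int V\rho\le Ca^\gamma.$$

The result then follows from Proposition 6.1.

*The Coulomb case.* For each $t$, the potential $V(t)$ is superharmonic, and it is bounded and Lipschitz by the Hardy inequality. If $f\ge1$ is Lipschitz and superharmonic and $g\in H^1$, then $\int\nabla f\cdot\nabla(|g|^2/f)\ge0$, which gives

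$$\|g\,\nabla f/f\|_2\le2\|\nabla g\|_2. \tag{6.6}$$

Fix $t_0\le T<t_1$ and $\Lambda\ge1$. For $T\le t\le t_1$, define

$$\Phi(t)=\int_T^tV\,\frac{dt'}{t'},\qquad\Psi=\int_T^{t_1}\Big(\frac T{t'}\Big)^{1/4}V\,\frac{dt'}{t'},\qquad g=\chi(\Psi/\Lambda)\,v(T).$$

The constants below do not depend on $T,t_1,\Lambda$. Since the kernel $|x|^{-1}$ is positive definite, (6.5) implies $\int V(t')\rho(T)\le C$. Hence

$$\|v(T)-g\|_2^2\le2\Lambda^{-1}\int\Psi\rho(T)\le C\Lambda^{-1}.$$

By (6.6) with $f=\Lambda+\Psi$, applied to $v(T)$, we have $\|\nabla g\|_2\le C\|\nabla v(T)\|_2\le CT^{1/2}$. On the support of $g$, we have $\Phi(t)\le\Lambda(t/T)^{1/4}$. Applying (6.6) with $f=1+\Phi(t)$, we obtain

$$\|\nabla(e^{-i\kappa\Phi(t)}g)\|_2\le C\Lambda(t/T)^{1/4}T^{1/2}.$$

We now test (2.1) against $e^{-i\kappa\Phi}g$. The potential terms cancel, and therefore

$$|\langle e^{i\kappa\Phi(t_1)}v(t_1)-v(T),g\rangle|\le C\Lambda T^{1/4}\int_T^\infty t^{-7/4}\|\nabla v\|_2\,dt\le C\Lambda\Big(\int_T^\infty t^{-2}\|\nabla v\|_2^2\,dt\Big)^{1/2}.$$

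Since $\|v(t_1)\|_2=\|v(T)\|_2$, it follows that

$$\|e^{i\kappa\Phi(t_1)}v(t_1)-v(T)\|_2^2\le C\Lambda^{-1/2}+C\Lambda\Big(\int_T^\infty t^{-2}\|\nabla v\|_2^2\,dt\Big)^{1/2}.$$

By (6.5), we may let $T\to\infty$ and then $\Lambda\to\infty$. Thus $e^{i\varphi_D}v$ converges in $L^2$, and so does $w$ by Proposition 4.3. ∎

**Proposition 6.3.** *The data of scattering solutions form a $G_\delta$ subset of $H^1$. If $\kappa>0$, that set is dense in $H^1$ when $\gamma=1$, and its intersection with $H^1_G$ is dense in $H^1_G$ for every admissible $G$ and every $\gamma$.*

**Proof.** Consider first the closed subset $\|u(0)\|_2\le m$ of $H^1$. By Proposition 4.2, part (1), the functions $\|w_+\|_2$ and $\|xw_+\|_2$ are lower semicontinuous there. The mass and the energy are continuous. For each integer $k\geq1$, the conditions

$$\|u(0)\|_2^2-\|w_+\|_2^2<1/k,\qquad2E(u)-\|xw_+\|_2^2<1/k$$

therefore define a relatively open set. By Lemma 4.1, the intersection of these sets consists exactly of the scattering data.

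By Remark 3.1, the property of scattering does not depend on $m$. Taking the union over integer $m$, we see that the non scattering data form a countable union of closed subsets of $H^1$. Density follows from Proposition 6.2. ∎

## 7 Asymptotics and wave operators for $u$

We finally express the results in terms of $u$. For a solution with phase $\varphi$, the modified free evolution is the unitary operator $U_\varphi(t)=M(t)D(t)e^{-i\varphi(t)}F$, that is,

$$(U_\varphi(t)f)(x)=(it)^{-n/2}\exp\Big(\frac{ix^2}{2t}-i\varphi\Big(t,\frac xt\Big)\Big)\,\widehat f\Big(\frac xt\Big).$$

Recall that the bound $m$ on the $L^2$ norm is arbitrary. It serves only to fix the time $t_0$ in (2.6).

**Proposition 7.1.** *Let $n\ge3$, $0<\gamma\le1$ and $\kappa\in\mathbb R$.*

*(1) For every solution $u\in\mathcal C(\mathbb R,H^1)$ of (1.1), $U_\varphi(t)^*u(t)$ converges weakly in $L^2$ to some $u_+\in H^1$ as $t\to\infty$. The map $u(0)\mapsto u_+$ is sequentially continuous from the weak topology of $H^1$ to that of $L^2$.*

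*(2) For every $u_+\in H^1$, there exists a solution $u\in\mathcal C(\mathbb R,H^1)$ of (1.1) such that*

$$\|u(t)-U_\varphi(t)u_+\|_2+\|\nabla u(t)-U_\varphi(t)\nabla u_+\|_2\to0\qquad\text{as }t\to\infty. \tag{7.1}$$

*It satisfies $\|u\|_2=\|u_+\|_2$ and $E(u)=\frac12\|\nabla u_+\|_2^2$.*

*(3) Let $u$ satisfy (7.1). Let $u_k$ be solutions, with phases $\varphi_k$, such that $u_k(0)$ is bounded in $H^1$ and tends to $u(0)$ in $L^2$. Then*

$$\sup_{t\ge t_0}\|U_{\varphi_k}(t)^*u_k(t)-U_\varphi(t)^*u(t)\|_2\to0.$$

*(4) If $u(0)\in H^1$ is radial, or invariant under an admissible group, then for every $a>0$,*

$$\|u(t)-U_\varphi(t)u_+\|_{L^2(|x|\ge at)}\to0\qquad\text{as }t\to\infty.$$

*(5) Let $\kappa>0$. If $\gamma=1$, then (7.1) holds for all data in a dense $G_\delta$ subset of $H^1$ containing $\Sigma$. For every $\gamma$ and every admissible $G$, it holds for all data in a dense $G_\delta$ subset of $H^1_G$ containing $\Sigma\cap H^1_G$.*

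*(6) If $\gamma>1/2$, the limits as $t\to\infty$ in (1), (4) and (5) remain valid with $\varphi$ replaced by the Dollard phase*

$$\varphi_D(t,\xi)=\kappa\int_{t_0}^t(|x|^{-\gamma}*|u(t')|^2)(t'\xi)\,dt',$$

*after multiplication of $\widehat u_+$ by a unimodular function.*

**Proof.** We have $FU_\varphi^*u=w$ and $FU_\varphi^*\nabla u=w_1$. Part (1) follows from Propositions 4.1 and 4.2. Part (2) follows from Proposition 5.1 and Lemma 4.1. Part (3) is Proposition 4.2, part (2), and Part (4) is Proposition 6.1. Part (5) follows from Propositions 6.2 and 6.3. Part (6) follows from Proposition 4.3 and dominated convergence. ∎

By time reversal the same results hold as $t\to-\infty$. In the cases covered by Part (5), a generic finite energy solution therefore scatters in both time directions.
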